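\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\En}{\mathrm H}
\newcommand{\btau}{\boldsymbol\tau}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thAM}{Theorem AM}
\newtheorem*{thGT}{Theorem GT}
\newtheorem*{thPYZ}{Theorem PYZ}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title{Diophantine approximation in Kleinian groups:\\ the theorems of Ahlfors and Khintchine on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
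\maketitle

\begin{abstract}
We show that the Ahlfors measure theorem remains true on curves. Let $G$ be any finitely generated Kleinian group acting on the $2$-sphere and let $\cC$ be a nondegenerate curve. If the limit set is not the whole sphere, then it meets $\cC$ in a set of zero length. If it is the whole sphere, then almost every point of $\cC$ is conical and a Khintchine-type theorem holds on $\cC$. Geometric finiteness is not assumed. The geometrically finite case settles, for the $2$-sphere, a conjecture and a question of Beresnevich, Ghosh, Simmons and Velani.
\end{abstract}

\section{The setup and main results}

A theorem about almost every point of a sphere gives no information about a prescribed curve on it. The purpose of a ``manifold'' theory is to show that sufficiently curved submanifolds inherit such theorems nevertheless. Beresnevich, Ghosh, Simmons \& Velani \cite{BGSV} proposed a theory of this kind for geometrically finite Kleinian groups. We establish it on the $2$-sphere, for all finitely generated groups.

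Throughout, $G$ is a nonelementary, finitely generated, discrete group of orientation-preserving isometries of hyperbolic $3$-space. We write $\rho$ for the hyperbolic metric, $o$ for the origin of the ball model, $\Lambda\subseteq S^2$ for the limit set and $m$ for Lebesgue measure on $S^2$. The group is \emph{of the first kind} if $\Lambda=S^2$, \emph{of the second kind} if not, and a \emph{lattice} if its quotient has finite volume. For $g\in G$ put $L_g:=(1-|go|^2)^{-1}\asymp e^{\rho(o,go)}$. A point $\xi\in\Lambda$ is \emph{conical} if infinitely many points of $Go$ lie within a bounded distance of the ray from $o$ to $\xi$.

We call a $C^4$ curve $\cC\subset S^2$ \emph{nondegenerate} if its torsion, as a curve in $\R^3$, is nonzero almost everywhere. Every connected analytic curve not contained in a circle is an example. Normalised length on $\cC$ is denoted by $|\cdot|_{\cC}$.

\subsection{An Ahlfors-type theorem and curves meeting $\Lambda$}

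The following statement includes the Ahlfors measure conjecture \cite{Ahl}. It was proved for tame groups by Canary \cite{Can93}, after work of Thurston and Bonahon \cite{Bon}. Tameness was proved by Agol \cite{Agol} and Calegari \& Gabai \cite{CG}.

\begin{thAM}
If $G$ is of the second kind, then $m(\Lambda)=0$. If $G$ is of the first kind, then $\sum_{g\in G}L_g^{-2}=\infty$ and $m$-almost every point is conical.
\end{thAM}

It is asked in \cite[Question 4.1]{BGSV} whether the limit set of a geometrically finite group of the second kind can meet a nondegenerate manifold in a set of positive measure. On $S^2$ the answer is no, even without geometric finiteness. Let $\Lambda(\ep)$ be the $\ep$-neighbourhood of $\Lambda$.

\begin{theorem}\label{T1}
Let $G$ be a nonelementary, finitely generated Kleinian group and let $\cC$ be a nondegenerate curve.
\begin{itemize}
\item[(i)] If $G$ is of the second kind, then $|\cC\cap\Lambda|_{\cC}=0$. If moreover $\cC$ is compact with nowhere vanishing torsion, then there is $\theta>0$ such that
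\[
|\cC\cap\Lambda(\ep)|_{\cC}\ \ll\ m(\Lambda(\ep))^{\theta}\qquad(0<\ep<1).
\]
\item[(ii)] If $G$ is of the first kind, then almost every point of $\cC$ is conical.
\end{itemize}
\end{theorem}

\begin{rem}
In particular, an analytic arc that meets a limit set $\Lambda\neq S^2$ in positive length is an arc of a circle. Circles must be excluded, as the Apollonian gasket shows. By Fubini's theorem, Theorem~AM gives the qualitative conclusions for almost every rotation of $\cC$. The point is that they hold for $\cC$ itself.
\end{rem}

\begin{rem}
The main case is that of geometrically infinite groups. There $\dim\Lambda=2$, by a theorem of Bishop \& Jones \cite{BJ}, the convex core has infinite volume and there is no spectral gap. For Ratner-type theorems in infinite volume, which concern the closures of geodesic planes, see McMullen, Mohammadi \& Oh \cite{MMO} and Mj \cite{Mj}.
\end{rem}

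\subsection{A Khintchine-type theorem on curves}

Given $y\in\Lambda$ and a decreasing function $\psi:\R^+\to\R^+$, let
\[
W_y(\psi):=\{\xi\in\Lambda:\ |\xi-g(y)|<\psi(L_g)\ \text{ for infinitely many } g\in G\}.
\]
For a lattice, with $y$ a parabolic or hyperbolic fixed point, $m(W_y(\psi))$ is governed by the series $\sum\psi(r)^2r$. This goes back to Patterson \cite{Pat} and Sullivan \cite{Sul82}. The ``Dream Theorem'' for analytic curves, conjectured in \cite[Conjecture 3B]{BGSV}, says that the same series governs $|\cC\cap W_y(\psi)|_{\cC}$. Its classical model is the Khintchine theorem on manifolds, for which see \cite{Ber,BY}. By Theorem~\ref{T1}, only groups of the first kind need to be considered.

\begin{theorem}\label{T2}
Let $G$ be a finitely generated Kleinian group of the first kind, let $y$ be a hyperbolic (that is, loxodromic) fixed point or a parabolic fixed point of rank two, and let $\cC$ be a nondegenerate curve. If $G$ is not a lattice, assume that $r\psi(r)$ is decreasing. Then
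\[
|\cC\cap W_y(\psi)|_{\cC}=
\begin{cases}
0&\text{if }\ \sum_{g\in G}\psi(L_g)^2<\infty,\\[1ex]
1&\text{if }\ \sum_{g\in G}\psi(L_g)^2=\infty.
\end{cases}
\]
\end{theorem}

\begin{rem} Two special cases are worth recording.
\begin{itemize}
\item[(i)] For a lattice, $\#\{g:L_g\le r\}\asymp r^2$. We obtain Conjecture~3B of \cite{BGSV}, and hence Sullivan's logarithm law for almost every direction in $\cC$ (see \cite[\S4.2]{BGSV}).
\item[(ii)] For the fibre group of a closed hyperbolic $3$-manifold fibring over the circle, the count is $\asymp r^2/\sqrt{\log r}$ \cite{PS}. So for $\psi(r)=r^{-1}(\log r)^{-\alpha}$ with $\alpha\ge0$, the measure is full exactly when $\alpha\le1/4$. For a lattice the threshold is $1/2$.
\end{itemize}
\end{rem}

\subsection{An invariance theorem for expanding curves}

From now on we use the upper half-space $\HH^3=\C\times(0,\infty)$, with $o=(0,1)$. Give $\GG:=PSL_2(\C)$ a left-invariant Riemannian metric $d$, and write $n_w:z\mapsto z+w$ and $a_h:z\mapsto hz$. Thus $n_za_ho=(z,|h|)$. For a function $F$ on $\GG$, let $\|F\|$ be the sum of its supremum norm and its Lipschitz constant. Let $\cK_R$ be the closed $R$-neighbourhood of the convex hull of $\Lambda$. It is convex.

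By an \emph{arc} we mean an injective, unit speed, $C^4$ map $\zeta:I\to\C$ on a compact interval, whose curvature $\varkappa$ satisfies $\varkappa'\ne0$ everywhere. Under stereographic projection the zeros of the torsion become the zeros of $\varkappa'$, since both mean third order contact with a circle. So it is enough to prove Theorems~\ref{T1} \& \ref{T2} for arcs. Both come from the following statement.

\begin{theorem}\label{T3}
Let $G$ be a nonelementary, finitely generated Kleinian group, let $\zeta$ be an arc, and let $R\geq0$ and $0<c\le1$. There is $\eta=\eta(c)>0$, depending also on $G,\zeta,R$, such that
\[
\Big|\int_I\omega(s)\,\big(F(n_{\zeta(s)+hw}\,a_h)-F(n_{\zeta(s)}\,a_h)\big)\,ds\Big|\ \ll\ h^{\eta}\,\|F\|
\]
for all $0<h\le1$ and $|w|\le3$, all $\omega:I\to[-1,1]$ with Lipschitz constant at most $h^{c-1}$, and all left $G$-invariant $F:\GG\to\R$ such that $F(x)=0$ whenever $xo\notin\cK_R$.
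\end{theorem}

Thus a curve expanded by the geodesic flow becomes invariant under the whole horospherical group at an exponential rate, although it may have no limit distribution. The closest earlier contributions known to us concern lattices.

\begin{itemize}
\item \emph{Equidistribution of curves.} Shah \cite{Shah} used Ratner's theorems to show that expanded analytic curves equidistribute in finite volume hyperbolic manifolds. This gives no rate.
\item \emph{Effective equidistribution.} Lindenstrauss \& Mohammadi \cite{LM} and Lindenstrauss, Mohammadi \& Wang \cite{LMW} obtained rates for unipotent orbits in arithmetic quotients of $SL_2(\C)$. Yang \cite{Yang} treated curves in $SL_3(\R)/SL_3(\mathbb Z)$. We follow the three-stage plan of \cite{LM,LMW}: find a little transversal dimension, increase it by a projection theorem, and conclude in $L^2$.
\item \emph{Random walks.} B\'enard \& He \cite{BH} used submodularity to handle boxes with sides of different lengths, and our Lemma~\ref{grow} borrows this idea. B\'enard, He \& Zhang \cite{BHZ} derived Khintchine's theorem for self-similar measures from effective equidistribution.
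\end{itemize}

\noindent Here the first stage uses the torsion of the curve in place of an arithmetic closing lemma, and the last uses Plancherel's theorem in place of a spectral gap. Polynomial growth of the thick part of the convex core replaces finite volume.

\section{Proof of Theorems \ref{T1} \& \ref{T2}}

In this section we assume Theorem~\ref{T3}. We use it to replace length on the curve by area, one scale at a time.

\subsection{Preliminaries}

Let $w_0,w_1,\dots$ be independent random points of $\C$ with a common smooth radial density, positive exactly on the open unit disc. Let $\chi$ be the density of $\sum_i e^{-i}w_i$. It is smooth, supported in $|w|\le2$ and positive on $|w|\le1$. Put $\chi_j(w):=e^{2j}\chi(e^jw)$. For a bounded function $U$ on $\C$ we have $U*\chi_{j-1}(z)=\mathbb E\,[U*\chi_j(z+e^{1-j}w_0)]$. Define
\[
\Delta_j(U,\omega):=\int_I\omega(s)\,(U*\chi_{j-1}-U*\chi_j)(\zeta(s))\,ds,\qquad \Delta_j(U):=\Delta_j(U,1).
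\]
Suppose that $U(z)=f(n_za_{e^{-j}})$ with $f$ left $G$-invariant, and put $\bar f(x):=\int f(xn_w)\chi(w)\,dw$. Then $U*\chi_j(z)=\bar f(n_za_{e^{-j}})$. So, if $\bar f$ and $\omega$ satisfy the conditions of Theorem~\ref{T3},
\begin{equation}\label{step}
|\Delta_j(U,\omega)|\ \ll\ e^{-\eta(c)j}\,\|\bar f\|.
\end{equation}

Let $\GG_0$ be the stabiliser of $0\in\C$. For $b\in\GG_0$ near the identity and $h>0$ we have $d(a_h^{-1}ba_h,1)\ll\max\{1,h\}\,d(b,1)$. The norm of $\bar f$ depends only on the regularity of $f$ along $\GG_0$.

\begin{lemma}\label{lip}
Suppose that $|f|\le f^*$, and that $|f(xb)-f(x)|\le d(b,1)f^*(x)$ for all $x$ and all $b\in\GG_0$ near the identity. Then $\|\bar f\|\ll\sup_x\int_{|w|\le3}f^*(xn_w)\,dw$.
\end{lemma}

\begin{proof}
For $k\in\GG$ near the identity and $|w|\le2$ we have $kn_w=n_{k(w)}b$, with $b\in\GG_0$ and $d(b,1)\ll d(k,1)$. In the integral defining $\bar f(xk)$, remove $b$ by the hypothesis and take $k(w)$ as the new variable. This changes the density $\chi$ by $O(d(k,1))$.
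\end{proof}

\subsection{Proof of Theorem \ref{T1}(i)}

Choose $R$ so that $(z,1)\in\cK_R$ for every $z$ within distance $10$ of the arc. If such a $z$ lies in $\Lambda$, then $(z,h)\in\cK_R$ for all $h\le1$. Let $\beta:\HH^3\to[0,1]$ be a $G$-invariant Lipschitz function, equal to $1$ on $\cK_{R+3}$ and to $0$ off $\cK_{R+4}$. For large $N$ put $U(z):=\beta(z,e^{-N})$. Near the arc, $U$ is supported within $O(e^{-N})$ of $\Lambda$. Also $U*\chi_N=1$ at the points of the arc within $e^{-N}$ of $\Lambda$.

For $1\le j\le N$ take $f(x):=\beta(xa_{e^{j-N}}o)$. Lemma~\ref{lip} gives $\|\bar f\|\ll1$. If $z$ is within distance $3$ of the arc and $U*\chi_j(z)\neq0$, then $(z,e^{-j})\in\cK_{R+6}$ by convexity. We may therefore cut $\bar f$ off outside $\cK_{R+7}$ without changing the values that enter \eqref{step}. Hence $|\Delta_j(U)|\ll e^{-\eta j}$. Summing, for every $0\le j\le N$ we get
\[
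|\{s:\operatorname{dist}(\zeta(s),\Lambda)\le e^{-N}\}|\ \le\ \int_IU*\chi_j(\zeta(s))\,ds+O(e^{-\eta j})\ \ll\ e^{2j}\,m(\Lambda(e^{-N}))+e^{-\eta j}.
\]
Since $m(\Lambda(e^{-N}))\gg e^{-2N}$, we may choose $j\le N$ with $e^{-3j}\asymp m(\Lambda(e^{-N}))$. This proves the inequality in (i). Its right-hand side tends to zero with $\ep$, by Theorem~AM. \qed

\subsection{Proof of Theorems \ref{T1}(ii) \& \ref{T2}}

Now $G$ is of the first kind, so the support condition in Theorem~\ref{T3} is empty. Let $(\ep_n)_{n\geq1}$ satisfy $1/n\le\ep_n\le1$, and assume that it is decreasing if $G$ is not a lattice. Fix a large constant $R_1$ and a Lipschitz function $\beta:[0,\infty]\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Put
\[
f_n(x):=\sum_{g\in G}\beta\Big(\frac{\rho(xo,go)}{R_1}\Big)\,\beta\Big(\frac{|x^{-1}gy|}{\ep_n}\Big),\qquad X_n(z):=f_n(n_za_{e^{-n}}),\qquad Z_N:=\sum_{n\le N}X_n.
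\]
Then $X_n\ll1$, and $X_n$ has Lipschitz constant $O(ne^n)$. Also put
\[
p_n:=e^{-2n}\,\#\{g:n\le\rho(o,go)<n+1\}\ll1,\qquad \Sigma_N:=1+\sum_{n\le N}\ep_n^2p_n.
\]
For a lattice, $p_n\asymp1$ for large $n$.

\begin{proposition}\label{P}
At almost every point of the arc, $Z_\infty$ is finite if $\Sigma_\infty<\infty$ and infinite if $\Sigma_\infty=\infty$.
\end{proposition}

We first deduce the theorems. If $\ep_n\equiv1$, then $\Sigma_\infty=\infty$ by Theorem~AM, and a point with $Z_\infty=\infty$ is conical. This gives Theorem~\ref{T1}(ii).

For Theorem~\ref{T2} take $\ep_n:=\min\{1,\max\{1/n,\,C_1e^n\psi(C_2e^n)\}\}$. For any $C_1,C_2>0$, the series $\Sigma_\infty$ and $\sum\psi(L_g)^2$ converge or diverge together. For lattices this is Cauchy condensation. Otherwise, note that shifting the index of the decreasing sequence $\ep_n$ changes $\Sigma_N$ by $O(1)$.

In the divergence case take $C_1=1/5$ and $C_2$ large. By Proposition~\ref{P} for the sequence $1/n$, the indices with $\ep_n=1/n$ make an almost everywhere finite contribution to $Z_\infty$. For any other index, $X_n(\xi)>0$ gives some $g$ with $e^n\ll L_g\le C_2e^n$ such that the chordal distance from $\xi$ to $gy$ is at most $4\ep_ne^{-n}<\psi(L_g)$. So almost every $\xi$ lies in $W_y(\psi)$.

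In the convergence case $r\psi(r)\to0$, by Theorem~AM when $G$ is not a lattice. Take $C_2=1$ and $C_1$ large. A point $\xi\in W_y(\psi)\setminus Gy$ is approximated by infinitely many $g$ that minimise $L_g$ in their coset of the stabiliser of $y$. For these $g$, our assumption on $y$ keeps $g^{-1}o$ outside a fixed neighbourhood of $y$, so $go$ is within a bounded distance of the ray from $o$ to $gy$ (compare \cite[\S2.1]{BGSV}). If $R_1$ is large, it follows that $X_n(\xi)\ge1$ for $n=\lfloor\log L_g\rfloor$ large. Hence $Z_\infty(\xi)=\infty$, and such $\xi$ form a null set.

The proof of Proposition~\ref{P} needs two lemmas. Put
\[
f_n^*(x):=\#\{g:\rho(xo,go)\le3R_1,\ |x^{-1}gy|\le3\ep_n\},\qquad S_j(x):=\sum_{j\le n\le N}f_n^*(xa_{e^{j-n}}).
\]
A constant multiple of $f_n^*$ satisfies the hypothesis of Lemma~\ref{lip} for $f_n$.

\begin{lemma}\label{moments}
Uniformly in $x$, $j$ and $N$, we have $\int_{|w|\le3}S_j(xn_w)^i\,dw\ll\Sigma_N^i$ for $i=1,2$.
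\end{lemma}

\begin{proof}
We first show that for all $o'\in\HH^3$ and $L\ge0$,
\begin{equation}\label{green}
\sum_{\rho(o',go)\le L}e^{-2\rho(o',go)}\ \ll\ 1+\sum_{n\le L}p_n.
\end{equation}
In the visual sphere of $o'$, attach to each such $g$ the cap of radius $e^{-\rho(o',go)}$ about the direction of $go$. Choose disjoint caps greedily, largest first, and let $g_l$ be the chosen elements. Then $\sum_le^{-2\rho(o',g_lo)}\ll1$. The cap of any $g$ meets a chosen cap that is at least as large, and for the corresponding $l$ we have $\rho(o',go)=\rho(o',g_lo)+\rho(o,g_l^{-1}go)+O(1)$. This gives \eqref{green}.

Whenever $x^{-1}go$ is within $3R_1+3$ of $(x^{-1}gy,e^{j-n})$, call the disc with centre $x^{-1}gy$ and radius $3\ep_ne^{j-n}$ a disc of generation $n$. Then $S_j(xn_w)$ is at most the number of discs of generations $j,\dots,N$ that contain $w$. A set of diameter $O(e^{j-n})$ meets $O(1)$ discs of generation $n$.

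Let $k\ge j$ and let $D$ be any disc of radius at most $9e^{j-k}$, with centre $w'$. We claim that the discs of generations $k,\dots,N$ that meet $D$ have total area $O(e^{2(j-k)}\Sigma_N)$. Put $o':=x(w',e^{j-k})$. A disc of generation $n\geq k$ that meets $D$ has $\rho(o',go)=n-k+O(1)$ and area $\asymp e^{2(j-k)}\ep_n^2e^{-2\rho(o',go)}$. There are $O(e^{2(n-k)})$ of them, which proves the claim for lattices. Otherwise use $\ep_n\le\ep_{n-k+1}$, \eqref{green} and partial summation. The case $k=j$ proves the lemma for $i=1$.

For $i=2$ we sum the area of $D'$ over pairs of intersecting discs $D,D'$ of generations $n\le n'$, where $D$ meets $\{|w|\le3\}$. Let $k:=n+\lceil\log(1/\ep_n)\rceil$. By the claim, the discs with $n'\ge k$ contribute $O(\Sigma_N\operatorname{area}D)$ for each $D$, and so $O(\Sigma_N^2)$ in all. Those with $n'<k$ contribute $O(\sum_{n\le n'\le N}\ep_{n'}^2e^{2(j-n')})$ for each $D$. If $(\ep_n)$ decreases, this is $O(\operatorname{area}D)$. For a lattice, sum it over the $O(e^{2(n-j)})$ discs of generation $n$ and then over $n$, to get $O(\Sigma_N)$.
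\end{proof}

\begin{lemma}\label{transfer}
There is $\eta'>0$ such that $|\Delta_j(Z_N^i)|\ll e^{-\eta'j}\Sigma_N^i$ for all $j,N\geq1$ and $i=1,2$.
\end{lemma}

\begin{proof}
Put $c_1:=\frac12\min\{1,\eta(1)\}$ and $c_2:=\frac12\min\{c_1,\eta(c_1/2)\}$. Write $Z_N=Z'+Z''+Z'''$, according as $n\le(1-c_1)j$, or $(1-c_1)j<n\le(1-c_2)j$, or $n>(1-c_2)j$.

The function $Z'+Z''$ is $O(j)$, and it varies by $O(j^2e^{-c_2j})$ over distances $O(e^{-j})$. So the required bound is immediate for this function and for its square.

The functions $Z'''$ and $(2Z''+Z''')Z'''$ have the form $f(n_za_{e^{-j}})$, with $f$ built from the functions $f_n(xa_{e^{j-n}})$. In Lemma~\ref{lip} we may take $f^*\ll j+e^{c_2j}+S_j$ for the first and $f^*\ll(e^{c_1j}+S_j)(j+S_j)$ for the second. By Lemma~\ref{moments}, $\|\bar f\|$ is $O(e^{c_2j}\Sigma_N)$ and $O(je^{c_1j}\Sigma_N^2)$ respectively. Now apply \eqref{step} with $c=1$.

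The remaining term is $Z'Z'''$. Since $Z'$ varies by $O(j^2e^{-c_1j})$ over distances $O(e^{-j})$, we have $\Delta_j(Z'Z''')=\Delta_j(Z''',Z'\circ\zeta)+O(j^3e^{-c_1j}\Sigma_N)$. After division by a constant multiple of $j$, the weight $Z'\circ\zeta$ is admissible in \eqref{step} with $c=c_1/2$. This gives the bound $O(je^{(c_2-\eta(c_1/2))j}\Sigma_N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
As $Z_N$ is continuous, summing Lemma~\ref{transfer} gives
\begin{equation}\label{tr}
\int_IZ_N^i(\zeta(s))\,ds=\int_I(Z_N^i*\chi_j)(\zeta(s))\,ds+O(e^{-\eta'j}\Sigma_N^i).
\end{equation}
By Lemma~\ref{moments}, $Z_N^i*\chi_j\ll(j+\Sigma_N)^i$. Taking $i=j=1$ proves the convergence case.

Suppose that $\Sigma_\infty=\infty$. For a disc $D$ of radius at most $1$ centred on the arc, put $p_n(D):=e^{-2n}\#\{g:go\in D\times(e^{-n-1},e^{-n}]\}$. We claim that
\begin{equation}\label{equi}
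\liminf_{N\to\infty}\ \Sigma_N^{-1}\sum_{n\le N}\ep_n^2\,p_n(D)\ \gg\ \operatorname{area}D.
\end{equation}
For a lattice, $p_n(D)\gg\operatorname{area}D$ for large $n$, by the equidistribution of orbit points \cite{Rob}. Otherwise, normalise the measures $\sum_{\rho(o,go)\le L}e^{-2\rho(o,go)}\delta_{go}$. Their masses tend to infinity while each unit shell has mass $O(1)$, so every weak limit is a conformal measure of dimension $2$. As $\sum L_g^{-2}=\infty$, the only such measure is $m$ \cite{Sul79,Rob}. This gives \eqref{equi} for $\ep_n\equiv1$, and then for decreasing $\ep_n$ by partial summation.

Fix $g_1\in G$ with $g_1y\ne y$. If $go=(z,h)$, then $(n_za_h)^{-1}g$ fixes $o$, so it cannot send both $y$ and $g_1y$ close to $\infty$. Hence some $g'\in\{g,gg_1\}$ satisfies $|g'y-z|\ll h$. If $g$ is counted by $p_n(D)$ and $R_1$ is large, then the $g'$-term of $X_n$ equals $1$ on the disc of radius $\ep_ne^{-n}$ about $g'y$. Applying \eqref{equi} to discs of radius $e^{-j}/2$, we find that $\liminf_N\Sigma_N^{-1}Z_N*\chi_j\gg1$ on the arc, uniformly in $j$.

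Now let $I'$ be any subinterval of $I$. Apply \eqref{tr} to $I'$, with first $j$ and then $N$ large. With Fatou's lemma this gives
\[
\int_{I'}Z_N(\zeta(s))\,ds\gg|I'|\,\Sigma_N,\qquad\int_{I'}Z_N^2(\zeta(s))\,ds\ll|I'|\,\Sigma_N^2,
\]
with constants independent of $I'$. By the Paley--Zygmund inequality, $Z_\infty\circ\zeta$ is infinite on a fixed proportion of $I'$. The Lebesgue density theorem completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We first show that the expanded curve occupies very little volume in the quotient. Its osculating circles can then be moved by $G$ into a single bounded region of the three-dimensional space of circles. At a suitable scale they form a set of dimension greater than two, whereas the circles on which invariance fails form a set of dimension at most two.

By Selberg's lemma we may assume that $G$ is torsion free. Put $M:=G\backslash\HH^3$. Enlarge $R$ so that $(\zeta(s),1)\in\cK_R$ for all $s$, and for $0<h\le1$ let
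\[
I(h):=\{s\in I:(\zeta(s),h)\in\cK_{R+5}\}.
\]
By convexity, $I(h)$ shrinks as $h$ decreases.

\subsection{The growth of the convex core}

Fix $\mu>0$ smaller than both $1$ and the Margulis constant. A point is \emph{thin} if some nontrivial element of $G$ moves it by less than $\mu$, and \emph{thick} otherwise. The components of the thin part of $\HH^3$ are horoballs and tubes about geodesics. We take $\mu$ so small that all the points $(\zeta(s),1)$ are thick. Remove cusp neighbourhoods lying at distance more than $R+6$ from the thick part of $M$, and call the result $M^0$.

A map from a finite type surface $S$ to $M$ is \emph{straight} if there is a triangulation of $S$, with vertices at the punctures and at one further point, such that the triangles are mapped totally geodesically and the punctures go out the cusps. We use geometric tameness \cite{Agol,CG,Bon,Can93} in the following form. For the one-vertex surfaces see \cite{Can96}.

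\begin{thGT}
The manifold $M^0$ has finitely many ends. Each either has a neighbourhood missing the convex core or is degenerate. For a degenerate end there is a subset $S\times[0,\infty)$ of $M$ that meets $M^0$ in a neighbourhood $S^0\times[0,\infty)$ of the end, with $S^0\subseteq S$ compact. There are also straight surfaces $f_n:S\to S\times[0,\infty)$, properly homotopic there to $S\times\{0\}$, that leave every compact set.
\end{thGT}

Let $E$ be the union of the neighbourhoods $S^0\times[0,\infty)$. For incompressible ends, the next lemma is essentially the Volume Growth Theorem, conjectured by McMullen and proved by Brock, Canary \& Minsky \cite{BCM} and by Bowditch. We give a proof that covers all ends. It interpolates between surfaces as in Canary's Filling Theorem \cite{Can96}, and uses an uncrossing argument of Bienstock \& Seymour \cite{BS}.

\begin{lemma}\label{poly}
Let $K\subseteq M^0$ be compact and let $M'$ be the thick part of $E\cup K$. There is $k$ such that the points joined to a given point by paths in $M'$ of length at most $L$, where $L\geq1$, are covered by $O(L^k)$ unit balls.
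\end{lemma}

\begin{proof}
\emph{Step 1.} A \emph{sweepout} of a set $Z$ is a finite sequence of sets $\emptyset=\Omega_0,\dots,\Omega_l\supseteq Z$, taken up to null sets. Its \emph{width} is the maximum of the perimeters of the $\Omega_i$ and the volumes of the $\Omega_i\triangle\Omega_{i+1}$. We show that the compact subsets $Z$ of the $1$-neighbourhood of $M'$ have sweepouts of uniformly bounded width. This neighbourhood lies in the union of $E$ and a compact set, and sweepouts can be performed one after another. So we may assume that $Z\subset S^0\times[h_0,h_1]$ for one degenerate end, where $f_0$ misses $S^0\times[h_0,\infty)$.

Choose $f_n$ missing $S^0\times[0,h_1]$. One passes from $f_0$ to $f_n$ through straight surfaces by finitely many flips of the triangulation \cite{Hat} and a move of the finite vertex. Modulo $2$, each operation changes the surface by the boundary of a bounded number of straight, possibly degenerate, tetrahedra. Let $\Omega_i$ be the set of points covered an odd number of times by the tetrahedra of the first $i$ operations. Its boundary lies in two straight surfaces. Straight triangles have bounded area and straight tetrahedra have bounded volume, so the width is bounded in terms of $S$.

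For large $h_2$, the connected set $S^0\times[h_2,\infty)$ misses $f_0$ and $f_n$ and has infinite volume. Hence it lies outside the last set $\Omega_l$. A generic vertical ray from $Z$ misses $f_0$ and crosses $f_n$ an odd number of times. Therefore $Z\subseteq\Omega_l$.

\emph{Step 2.} Put $r_0:=\mu/10$. Take a maximal $r_0$-separated subset of $M'$ and join points at distance at most $3r_0$. This graph has bounded degrees. It suffices to bound the size of a ball of radius $O(L)$ in it. Let $\mathcal T$ be a breadth-first spanning tree of that ball, with vertex set $V$, and sweep out the $4r_0$-neighbourhood of $V$. Let $V_i$ consist of the $v\in V$ such that $\Omega_i$ fills more than half of $B(v,r_0)$.

The balls $B(v,4r_0)$ are embedded and have bounded overlap. By the relative isoperimetric inequality, $\Omega_i$ has perimeter $\gg1$ in $B(v,4r_0)$ if an edge at $v$ leaves $V_i$, or if $\Omega_i$ fills between $1/4$ and $3/4$ of $B(v,r_0)$. At any other $v\in V_i\triangle V_{i+1}$, the set $\Omega_i\triangle\Omega_{i+1}$ fills a quarter of $B(v,r_0)$. So the set $\partial V_i$ of edges of $\mathcal T$ leaving $V_i$ and the set $V_i\triangle V_{i+1}$ both have bounded size. After inserting intermediate sets we have a sequence
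\[
\emptyset=V_0,\dots,V_l=V,\qquad\#(V_i\setminus V_{i-1})\le1,\qquad\#\partial V_i\le k,
\]
with $k$ independent of $L$.

\emph{Step 3.} Among such sequences minimise $\sum\#\partial V_i$, and then $\sum\#V_i$. Since $V_i$ could be replaced by $V_{i-1}\cup V_i$, we have $\#\partial(V_{i-1}\cup V_i)\ge\#\partial V_i$. Submodularity gives $\#\partial(V_{i-1}\cap V_i)\le\#\partial V_{i-1}$. Since $V_{i-1}$ could be replaced by $V_{i-1}\cap V_i$, minimality forces $V_{i-1}\subseteq V_i$.

The path in $\mathcal T$ from the first vertex added to the last has length $O(L)$ and contains an edge of every nonempty $\partial V_i$. Deleting its vertices leaves $O(L)$ subtrees, each with such a sequence for $k-1$. A tree with $k=0$ is a single vertex. By induction $\#V=O(L^k)$.
\end{proof}

\begin{lemma}\label{occupy}
Let $T,D\ge1$. For all $s\in I(e^{-T})$ outside a set of measure $O(Te^{-D/2})$, the point $(\zeta(s),e^{-T})$ is within $D$ of the thick part and projects into one of $O((Te^D)^{k+2})$ unit balls of $M$. Here $k$ does not depend on $T$ or $D$.
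\end{lemma}

\begin{proof}
Call $s$ exceptional if the ray $t\mapsto(\zeta(s),e^{-t})$ enters the thin part at a time $t\le T$ and stays there for time at least $D$. Some $g\in G$ then moves the entry point by exactly $\mu$, and moves every point of that thin component by less than $\mu$.

Fix $j=\lfloor t\rfloor$ and an interval of length $e^{-j}$ containing $s$. The corresponding entry points are thick and within bounded distance of each other, so there are $O(1)$ possible $g$. Rescale this piece of the arc to unit size. Then $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is bounded, and bounded away from the identity, so $P(z):=az+b-z(cz+d)$ has norm $\asymp1$. The upper right entry of $(n_za_h)^{-1}gn_za_h$ is $P(z)/h$. Hence $|P(z)|\ll e^{-D}$ at the rescaled point $z=\zeta(s)$, which is therefore within $O(e^{-D/2})$ of a root of $P$. Summing over the intervals and over $j$ bounds the exceptional set.

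Let $s\in I(e^{-T})$ be nonexceptional, and stop its ray at the last thick time $t^*\in[T-D,T]$. Replace each earlier passage through the thin part, of length $\ell\le D$ say, by the shortest path on the flat boundary of that component. In horospherical or cylindrical coordinates one sees that this detour has length $O(\sinh(\ell/2))$. The result is a thick path of length $O(Te^D)$.

By Theorem~GT, the thick points of the original segment project into $E\cup K_0$ for a fixed compact set $K_0$, which we take to contain the frontier of $E$ in $M^0$. A detour not contained in $E$ lies on one of the finitely many boundary components of the thin part of $M$ that meet $K_0$. Such a component is a torus or a flat cylinder. Outside a compact piece, each half of a cylinder either lies in $E$ or misses $E\cup K_0$, and a flat geodesic moves monotonically along the cylinder. So all the detours lie in $E\cup K$ for a fixed compact $K$. Now apply Lemma~\ref{poly}, and cover each ball of radius $D+1$ by $O(e^{2D})$ unit balls.
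\end{proof}

\subsection{Osculating circles and their entropy}\label{entropy}

Let $x(s)\in\GG$ be the M\"obius map with the same $2$-jet at $0$ as $\sigma\mapsto\zeta(s+\sigma)$, and put $x(s,h):=x(s)a_h$. The Schwarzian derivative of $\zeta$ is $\mathsf S=\varkappa^2/2+i\varkappa'$, and
\begin{equation}\label{ode}
x(s,h)^{-1}\,h\,\frac{\partial}{\partial s}x(s,h)=\begin{pmatrix}0&1\\-h^2\mathsf S(s)/2&0\end{pmatrix}.
\end{equation}
For $|\sigma|\le1$ we therefore have the first of the following estimates. The second is immediate from the definition.
\begin{equation}\label{frames}
x(s+h\sigma,h)=x(s,h)\,n_\sigma\,(1+O(h^2)),\qquad x(s,h)=n_{\zeta(s)}a_ha_{\zeta'(s)}(1+O(h)).
\end{equation}

The group $\GG$ acts linearly on the span of $1,\Re z,\Im z,|z|^2$ by $(uq)(z):=q(u^{-1}z)/|(u^{-1})'(z)|$. Let $q_u$ be the image of $\Im z$ under $u$. It is an equation of the circle $u(\R\cup\{\infty\})$. The stabiliser of $\Im z$ is $\GG_\R:=PSL_2(\R)$, and its orbit lies on the quadric
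\begin{equation}\label{quadric}
\{\alpha\Im z+v_0+v_1\Re z+v_2|z|^2:\ \alpha^2+v_1^2-4v_0v_2=1\}.
\end{equation}

From now on $\delta$ tends to zero along a sequence, and $o(1)$ refers to this limit. For a vector $q$, let $[q]_b$ be the grid cube of side $\delta^b$ that contains it. Fix a small ball $\cB$ about the identity of $\GG$.

A \emph{family at depth $t>0$} is a sequence of measurable sets $A\subseteq I(\delta^t)$ with $|A|\ge\delta^{o(1)}$. A \emph{chart} for it is a measurable decomposition
\[
x(s,\delta^t)=g(s)\,p\,u(s),\qquad g(s)\in G,\quad u(s)\in\cB\qquad(s\in A),
\]
where $p\in\GG$ depends only on $\delta$, and every unit ball contains at most $\delta^{-o(1)}$ points of $Gpo$. Every family contains a family with a chart. Indeed, apply Lemma~\ref{occupy} with $T=t\log(1/\delta)$ and with $D=o(T)$ so large that $Te^{-D/2}=o(|A|)$, and use the pigeonhole principle. This is the only use of finite generation from here on. For $a\geq0$ define
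\[
\phi(t,a):=\inf\ \liminf_{\delta\to0}\ \frac{\log\#\{[q_{u(s)}]_a:s\in A\}}{\log(1/\delta)}.
\]
The infimum is over all sequences $\delta\to0$ and all families at depth $t$ with a chart, and is $\infty$ if there are none. The function $\phi$ is nonnegative, and nondecreasing in $a$. Our aim is to find $t,a$ with $\phi(t,a)>2a$.

\medskip

We compare two depths. Let $0<r\le t$ and $a\geq2r$. Take a family $A$ at depth $t+r$, with a chart $x(s,\delta^{t+r})=g'(s)p'u'(s)$ in which $[q_{u'(s)}]_a$ takes at most $\delta^{-\lambda-o(1)}$ values. Cut $I$ into intervals $J$ of length $\delta^t$. Fix $\ep>0$ and a finite set of exponents $b\in[0,2t]$. By shrinking the family we arrange the following, in order.
\begin{itemize}
\item[(a)] There is also a chart $g(s)pu(s)$ at depth $t$, and $g(s)$ has a constant value $g_J$ on each $A\cap J$. Indeed, $g(s)$ takes only $\delta^{-o(1)}$ values on $J$.
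\item[(b)] For each chosen $b$, every value of $[q_{u(s)}]_b$ is taken on a set of measure at most $\delta^{\phi(t,b)-\ep}$. Indeed, there are $O(\delta^{-\phi(t,b)+\ep})$ other values, so by the definition of $\phi$ they are taken on a set of measure $o(|A|)$.
\item[(c)] Each nonempty $A\cap J$ has measure at least $\delta^{t+o(1)}$.
\end{itemize}

Pick $s_J\in A\cap J$ and put $q_J:=q_{u(s_J)}$. By \eqref{frames}, $q_{u(s)}=q_J+O(\delta^{2t})$ on $A\cap J$. Put $b_0:=\min\{a-r,2t\}\geq r$ and $Y:=[q_J]_{b_0}$. For each value of $Y$, let $u_Y$ be one of the elements $u(s_J)$ with that value. For all $s\in J$ define
\[
\hat u(s):=u_Y^{-1}p^{-1}g_J^{-1}x(s,\delta^t).
\]
This element is within $O(\delta^{b_0})$ of $\GG_\R$, and is near the identity if $s\in A$. For $s\in A$, let $\tau\in[-1,1]$ be the real multiple of $\delta^r$ nearest to $\hat u(s)(0)$, and put
\[
Q:=(n_\tau a_{\delta^r})^{-1}q_{\hat u(s)},\qquad\text{that is,}\qquad Q(z)=\delta^{-r}q_{\hat u(s)}(\tau+\delta^rz).
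\]

Now let $s$ be uniformly distributed on $A$, so that $J,Y,\tau,Q$ are random variables. We write $\En$ for Shannon entropy to the base $1/\delta$. We say that one variable \emph{determines} another if it leaves at most $\delta^{-o(1)}$ possibilities for it. The conditional entropy is then $o(1)$. The variables whose entropy we take have $\delta^{-O(1)}$ values, so events of probability $o(1)$ may be ignored.

By \eqref{frames} and (c), $\mathbb P(\tau\mid J)\le\delta^{r-o(1)}$, while $\tau$ takes $O(\delta^{-r})$ values. Let $s_1,s_2,s_3$ be copies of $s$ that share the same $J$ and are independent given $J$, and write $\btau=(\tau_1,\tau_2,\tau_3)$. Then $\En(\btau)$ and $\En(\btau\mid J)$ are both $3r+o(1)$. This has two consequences.
\begin{itemize}
\item[(d)] Conditioning on $\tau$ or $\btau$ changes the entropy of any function of $J$ by $o(1)$.
\item[(e)] With probability $1-o(1)$, the $\tau_i$ are $\delta^{o(1)}$-separated.
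\end{itemize}

\begin{lemma}\label{one}
We have $\En(Y,[Q]_a\mid\tau)\le\lambda+o(1)$.
\end{lemma}

\begin{proof}
Put $\gamma:=p^{-1}g_J^{-1}g'(s)p'$, so that $u(s)a_{\delta^r}=\gamma u'(s)$. The point $\gamma^{-1}o$ is within $O(1)$ of $u'(s)a_{\delta^{-r}}o$. The latter lies on the plane bounded by the circle $q_{u'(s)}=0$, at distance $r\log(1/\delta)+O(1)$ from $o$. Since $a\geq r$, the cube $[q_{u'(s)}]_a$ locates this part of the plane up to bounded distance, and it is covered by $O(\delta^{-r})$ unit balls. As $\gamma^{-1}o\in p'^{-1}Gpo$, there are at most $\delta^{-r-o(1)}$ possibilities for $\gamma$. Thus $\En(\gamma,[q_{u'(s)}]_a)\le\lambda+r+o(1)$.

This pair determines $Y$, because $q_{u(s)}=\gamma q_{u'(s)}$ and $\gamma$ acts with norm $O(\delta^{-r})$. The element $(n_\tau a_{\delta^r})^{-1}u_Y^{-1}\gamma$ is bounded, so the pair then determines $\tau$. The same bounded element sends $q_{u'(s)}$ to $Q$, so the pair determines $[Q]_a$. Finally subtract $\En(\tau)=r+o(1)$.
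\end{proof}

\subsection{Torsion and the initial dimension}

Nondegeneracy enters only in the next lemma. The osculating circle moves slowly along a rescaled piece of the curve, and its speed reveals the direction from which the piece arrived. Hence many pieces cannot look alike.

\begin{lemma}\label{initial}
We have $\phi(2t,4t)\ge t/3$ for all $t>0$.
\end{lemma}

\begin{proof}
Use \S\ref{entropy} with $r=t$ and $a=4t$. Then $b_0=2t$, so for $s=s_J+\delta^t\sigma\in J$ we have $\hat u(s)=k_Jn_\sigma(1+O(\delta^{2t}))$, where $k_J\in\GG_\R$ is near the identity. Put $\beta_J:=1/k_J(\infty)\in[-\frac12,\frac12]$. Let $\ell(s)$ be the coefficient of $|z|^2$ in $q_{\hat u(s)}$. The corresponding coefficient of $Q$ is $\delta^t\ell(s)$, so $[Q]_{4t}$ gives $\ell(s)$ up to $O(\delta^{3t})$.

For real $c$, the matrix $\left(\begin{smallmatrix}1&0\\ic&1\end{smallmatrix}\right)$ sends $\Im z$ to $\Im z+c|z|^2$. Also, $u$ sends $|z|^2$ to $|z-u(0)|^2/|u'(0)|$. Hence \eqref{ode} gives
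\[
\frac{d\ell}{d\sigma}=-\frac{\delta^{2t}\varkappa'(s_J)}{2k_J'(\sigma)}+O(\delta^{3t}).
\]
Integrate, using the variable $\xi=k_J(\sigma)$. Since $(k_J^{-1})'(\xi)$ is a constant multiple of $(1-\beta_J\xi)^{-2}$ and $\tau=k_J(\sigma)+O(\delta^t)$, we obtain
\[
\delta^{-2t}\ell(s)=\alpha_J+c_J\int_0^\tau\frac{d\xi}{(1-\beta_J\xi)^4}+O(\delta^t),\qquad|c_J|\asymp1,
\]
where $\alpha_J$ and $c_J$ depend only on $J$. The lower bound on $|c_J|$ comes from $\varkappa'\neq0$.

Take three samples satisfying (e), say with $\tau_1<\tau_2<\tau_3$. The cubes $[Q_i]_{4t}$ give the logarithm of
\[
\int_{\tau_2}^{\tau_3}\frac{d\xi}{(1-\beta\xi)^4}\ \Big/\int_{\tau_1}^{\tau_2}\frac{d\xi}{(1-\beta\xi)^4}
\]
at $\beta=\beta_J$, up to $\delta^{t-o(1)}$. The derivative of this logarithm in $\beta$ is the difference between the means of $4\xi/(1-\beta\xi)$ over the two intervals, with weights $\asymp1$. It is therefore $\gg\tau_3-\tau_1$. So the samples determine $[\beta_J]_t$.

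The cube $[\beta_J]_t$ locates $k_Ja_{\delta^{-t}}o$ up to bounded distance. This point is within $O(1)$ of $\hat u(s_J)a_{\delta^{-t}}o=u_Y^{-1}p^{-1}g_J^{-1}x(s_J)o$, and $x(s_J)$ is bounded. Thus $Y$ and $[\beta_J]_t$ locate $g_J^{-1}o$ up to bounded distance, and so determine $g_J$. In turn $g_J$ determines $J$, because $g_Jpo$ is within $O(1)$ of $(\zeta(s_J),\delta^t)$. By (d) and Lemma~\ref{one},
\[
t-o(1)\le\En(J\mid\btau)\le\sum_{i=1}^3\En(Y,[Q_i]_{4t}\mid\tau_i)+o(1)\le3\lambda+o(1).\qedhere
\]
\end{proof}

\subsection{A Kakeya-type estimate and the growth of dimension}

We need a special case of a theorem of Pramanik, Yang \& Zahl \cite[Theorem 1.7]{PYZ}, which extends Wolff's estimate for circles \cite{Wol}. Its use for projections goes back to K\"aenm\"aki, Orponen \& Venieri \cite{KOV}. Fix a bounded set $\mathcal V$ of real polynomials of degree at most two, and let $v^\Delta$ be the $\Delta$-neighbourhood of the graph of $v$ over $[-1,1]$.

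\begin{thPYZ}
There is $C$ such that the following holds for each $\ep>0$ and all small $\Delta$. If $\mathcal F\subset\mathcal V$ has at most $\Delta^{-\ep}\varrho/\Delta$ elements in every ball of radius $\varrho\ge\Delta$, then $\|\sum_{v\in\mathcal F}1_{v^\Delta}\|_{3/2}\le\Delta^{-C\ep}(\Delta\,\#\mathcal F)^{2/3}$.
\end{thPYZ}

Let $\nu$ be a measure on $\mathcal V$, of mass $|\nu|$, with $\nu(B(v,\varrho))\le K\varrho$ for all $v$ and all $\varrho\geq\Delta$. We deduce that for every $\ep>0$,
\begin{equation}\label{kakeya}
\int_{-1}^1\int\nu\{\tilde v:|\tilde v(\xi)-v(\xi)|\le\Delta\}^{1/2}\,d\nu(v)\,d\xi\ \ll\ \Delta^{-\ep}(K\Delta)^{1/2}|\nu|.
\end{equation}
Indeed, the left-hand side is $O(\Delta^{-1}\|\int1_{v^{2\Delta}}\,d\nu(v)\|_{3/2}^{3/2})$. Cut $\mathcal V$ into cubes of side $\Delta$. Those of mass less than $\Delta^{100}|\nu|$ are negligible, and the rest fall into $O(\log(1/\Delta))$ classes of comparable mass. Split a class $\mathcal F$ of cubes of mass $\asymp\mathsf w$ at random into $n\asymp K\Delta/\mathsf w$ parts. By Chernoff's bound we may assume that the centres in each part satisfy the hypothesis of Theorem~PYZ, at a scale comparable to $\Delta$. The class then contributes $O(\Delta^{-C\ep}\mathsf w\,n^{1/3}(\Delta\#\mathcal F)^{2/3})$ to the norm. Since $\mathsf w\,\#\mathcal F\ll|\nu|$ and $\ep$ is arbitrary, \eqref{kakeya} follows.

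\begin{lemma}\label{grow}
If $0<2r\le a$ and $a+r\le2t$, then
\[
\phi(t+r,a)\ \ge\ \tfrac13\phi(t,a-r)+\tfrac16\phi(t,a+r)+\tfrac12\inf_{0\le b\le r}\{\phi(t,a+b)+r-b\}.
\]
\end{lemma}

\begin{proof}
Denote the infimum by $\phi_*$. Use \S\ref{entropy}, with (b) imposed on an $\ep$-spaced net in $[a-r,a+r]$ that contains both endpoints. Here $b_0=a-r$. We omit the terms $o(1)$ from the entropy inequalities.

Let $v$ be the quadratic polynomial obtained by restricting $u_Y^{-1}q_J$ to $\R$. For $b\geq a-r$ put $W_b:=(Y,[v]_b)$ and $e_b:=\En(W_b)$. Since $u_Y^{-1}q_J$ is close to $\Im z$ and lies on \eqref{quadric}, the variables $W_b$ and $[q_J]_b$ determine each other. So (b) gives $e_{a\pm r}\geq\phi(t,a\pm r)-\ep$. Put
\[
P_1:=\En([v(\tau)]_{a+r}\mid W_a,\tau),\qquad P_2:=\En([v(\tau)]_a,[v'(\tau)]_a\mid Y,\tau).
\]
As $a+r\le2t$, the cube $[Q]_a$ determines $[v(\tau)]_{a+r}$ and $[v'(\tau)]_a$. Also $(W_a,\tau)$ determines the variables in $P_2$. Lemma~\ref{one}, (d) and the chain rule therefore give
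\begin{equation}\label{chain}
\lambda\ \geq\ e_{a-r}+P_2+P_1.
\end{equation}

Take three samples satisfying (e). By interpolation, $\btau$ and the cubes $[v(\tau_i)]_{a+r}$ determine $[v]_{a+r}$. Hence, by (d),
\begin{equation}\label{P1}
3P_1\ \ge\ e_{a+r}-e_a.
\end{equation}
Next write $v(\xi)=\sum_ic_i(\xi-\tau_i)^2$. Given $\btau$, the three cubes $[c_i]_a$ determine $[v]_a$, and $([v(\tau_i)]_a,[v'(\tau_i)]_a)$ determines the two cubes $[c_l]_a$ with $l\ne i$. The entropies of the three pairs formed from three variables sum to at least twice their joint entropy. Applying this given $(Y,\btau)$, we get
\begin{equation}\label{P2}
3P_2\ \geq\ 2(e_a-e_{a-r}).
\end{equation}

For a second bound on $P_1$, fix a value $W$ of $W_a$, and let $v_W$ be a corner of its cube. Let $\nu_W$ be the law of $\delta^{-a}(v-v_W)$ restricted to the event $W_a=W$, without normalisation. By (b) it satisfies the hypothesis of \eqref{kakeya} with $\Delta\asymp\delta^r$ and $K=\delta^{\phi_*-r-3\ep}$. Let $\Pi$ be the probability of the value actually taken by $(W_a,\tau,[v(\tau)]_{a+r})$. We use $\mathbb P(\tau\mid J)\le\delta^{r-o(1)}$ twice, once to bound $\Pi$ and once to take the expectation. The rescaled polynomials have bounded derivatives, so the sum over $\tau$ is bounded by the integral in \eqref{kakeya}, with $\Delta$ a large multiple of $\delta^r$. Since $\sum_W|\nu_W|=1$, we find that
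\[
\mathbb E\,\Pi^{1/2}\ \le\ \delta^{r/2-O(\ep)}(K\delta^r)^{1/2}\ =\ \delta^{(r+\phi_*)/2-O(\ep)}.
\]
By Jensen's inequality, $\En(W_a,\tau,[v(\tau)]_{a+r})\geq r+\phi_*-O(\ep)$. That is,
\begin{equation}\label{P3}
P_1\ \ge\ \phi_*-e_a-O(\ep).
\end{equation}
Insert \eqref{P2} into \eqref{chain}, together with the average of the two bounds for $P_1$ given by \eqref{P1} and \eqref{P3}. The terms in $e_a$ cancel, leaving $\lambda\geq\frac13e_{a-r}+\frac16e_{a+r}+\frac12\phi_*-O(\ep)$. Let $\ep\to0$.
\end{proof}

\begin{lemma}\label{boot}
There are $t,a>0$, with $t/a$ as large as we please, such that $\phi(t,a)>2a$.
\end{lemma}

\begin{proof}
Lemma~\ref{initial} gives $\phi(1,2)\geq\frac16$, and Lemma~\ref{grow} then gives $\phi(\frac32,\frac32)\geq\frac1{36}$. Choose a smooth function $\Theta$, equal to $0$ on $(-\infty,0]$ and to $\frac1{36}$ on $[\frac1{80},\infty)$, with $0\le\Theta'\le\frac52$. Fix $0<\upsilon\le\frac1{30}$. Since $\min\{\Theta',1\}\geq\frac25\Theta'$ and $-\frac13+\frac16+\frac15=\frac1{30}$, Taylor's theorem gives a constant $C$ such that
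\begin{equation}\label{wave}
\tfrac13\Theta(\xi-r)+\tfrac16\Theta(\xi+r)+\tfrac12\inf_{0\le b\le r}\{\Theta(\xi+b)+r-b\}\ \geq\ \Theta(\xi+\upsilon r)-Cr^2.
\end{equation}
Let $r$ be small and put $b_j:=\frac32-j\upsilon r$. As long as $b_j\geq2r$, we have by induction
\[
\phi(\tfrac32+jr,a)\ \geq\ \Theta(a-b_j)-Cjr^2\qquad(a\geq0).
\]
Indeed, this holds for $j=0$. The inductive step is trivial for $a\le2r$, follows from Lemma~\ref{grow} and \eqref{wave} for $2r\le a\le2$, and follows by monotonicity for $a\geq2$.

Take the last such $j$, and put $t:=\frac32+jr$ and $a:=\frac1{80}+3r$. Then $t\geq1/\upsilon$ and $\phi(t,a)\geq\frac1{36}-2Cr/\upsilon$. This exceeds $2a=\frac1{40}+6r$ when $r$ is small in terms of $\upsilon$.
\end{proof}

\subsection{Plancherel's theorem and the end of the proof}

Suppose that Theorem~\ref{T3} is false. Then there is a sequence of data $(h,w,\omega,F)$, with $h\to0$ and $\|F\|\le1$, for which the integral has modulus at least $h^{o(1)}$. Take $t,a$ from Lemma~\ref{boot} with $t\geq a/c$, and define $\delta$ by $h=\delta^{t+a}$. Put
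\[
\Phi(x):=F(xn_w)-F(x),\qquad\cA\Phi(x):=\int_0^1\Phi(xn_\sigma a_{\delta^a})\,d\sigma.
\]

In the integral of the theorem, replace $s$ by $s+\delta^t\sigma$ and average over $\sigma\in[0,1]$. The weight $\omega$ changes by $O(\delta^{ca})$, and by \eqref{frames},
\[
n_{\zeta(s+\delta^t\sigma)}\,a_h=x(s,\delta^t)\,n_\sigma\,a_{\delta^a}\,a_{\zeta'(s)}^{-1}\,(1+O(\delta^t)).
\]
On a suitable subinterval of length $\delta^{o(1)}$, the rotation $a_{\zeta'(s)}$ is constant up to a negligible error. We absorb it into $F$ and $w$. In this way we find $\vartheta=\delta^{o(1)}$ and sets $A\subseteq I$, with $|A|\geq\delta^{o(1)}$ and at distance at least $\delta^t$ from the ends of $I$, such that
\[
|\cA\Phi(x(s,\delta^t))|\geq3\vartheta\qquad(s\in A).
\]
For $s\in A$, the support condition on $F$ gives $(\zeta(s+\delta^t\sigma),h)\in\cK_{R+4}$ for some $\sigma\in[0,1]$. By convexity, $s\in I(\delta^t)$. So $A$ is a family at depth $t$. After shrinking it we have a chart, and $|\cA\Phi(pu(s))|\geq3\vartheta$ on $A$.

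Let $\cB'$ be the ball with twice the radius of $\cB$, and put $\mathcal E:=\{u\in\cB':|\cA\Phi(pu)|\geq2\vartheta\}$. We claim that $\mathcal E$ has Haar measure at most $\delta^{a-o(1)}$. Use the local coordinates $u=b\,n_za_{e^{i\theta}}$, where $b\in\GG_0$ and $b'(0)>0$. Fix $b$, and confine $\theta$ to an interval about some $\theta_0$ whose length is a small multiple of $\vartheta$. Put $w':=\delta^ae^{i\theta_0}w$, and let $U(z):=F(pbn_za_{\delta^a}a_{e^{i\theta_0}})$ for $|z|\le10$ and $U(z):=0$ otherwise. Then $\cA\Phi(pu)$ is within $\vartheta$ of
\[
V(z,\theta):=\int_0^1\big(U(z+\sigma e^{i\theta}+w')-U(z+\sigma e^{i\theta})\big)\,d\sigma.
\]
By Plancherel's theorem,
\[
\int_0^{2\pi}\!\!\int_\C|V|^2\,dz\,d\theta\ \ll\ \int_{\R^2}|\widehat U(\xi)|^2\min\{1,\delta^a|\xi|\}^2\int_0^{2\pi}\frac{d\theta}{1+|\xi|^2\cos^2\theta}\,d\xi\ \ll\ \delta^a,
\]
because the inner integral is $O(1/|\xi|)$. Now apply Chebyshev's inequality, sum over the $O(1/\vartheta)$ intervals and integrate over $b$. This proves the claim.

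The function $\cA\Phi$ has Lipschitz constant $O(\delta^{-a})$. Along $\GG_\R$ it has Lipschitz constant $O(1)$, by the identity $kn_\sigma=n_{k(\sigma)}b$ used in Lemma~\ref{lip}. So, for a small constant $c_0$ and each $s\in A$, the set $\mathcal E$ contains
\[
\{u(s)kk':\ k\in\GG_\R,\ d(k,1)\le c_0\vartheta,\quad k'\in\GG,\ d(k',1)\le c_0\vartheta\delta^a\}.
\]
This set has measure $\gg\vartheta^6\delta^{3a}$, and on it $q_u=q_{u(s)}+O(\delta^a)$. Choosing one $s$ for each value of $[q_{u(s)}]_a$ therefore gives subsets of $\mathcal E$ with bounded overlap. Hence there are at most $\delta^{-2a-o(1)}$ such values. Thus $\phi(t,a)\le2a$, contrary to the choice of $t$ and $a$. \qed

\section{Circles and higher dimensions}

Our results concern $S^2$ only. We do not prove Conjecture~3 of \cite{BGSV}, or answer its Question~4.1, on $S^d$ for $d\geq3$. There a set of circles can have positive dimension and still lie in a proper subsphere, so Lemma~\ref{grow} would need a substitute that detects subspheres.

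On $S^2$ the natural remaining case is that of a circle, for which Lemma~\ref{initial} can fail. Theorem~\ref{T1} reduces the classification of analytic arcs meeting $\Lambda$ in positive length to the following problem.

\begin{question}
Let $G$ be finitely generated and of the second kind. Must a circle that meets $\Lambda$ in a set of positive length be contained in $\Lambda$?
\end{question}

\end{document}
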